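\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Tangent maps of harmonic maps into CAT(0) spaces]
{Uniqueness and non-uniqueness of tangent maps for harmonic maps into CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tangent maps of a harmonic map into a space of nonpositive curvature are obtained along sequences of scales, and we study whether they depend on the sequence. When the target is any locally finite piecewise Euclidean CAT(0) complex, we show that the tangent map is unique, and is approached at a logarithmic rate, at every point of a planar domain and outside a set of codimension three in higher dimensions. For general CAT(0) targets uniqueness is false. We construct an embedded area-minimizing disc in a compact three-dimensional CAT(0) space which has a continuum of pairwise non-isometric tangent maps at one point. With infinite-dimensional targets, we show that any compact connected family of cones over closed geodesics of a given length is the family of tangent maps of a conformal harmonic map.
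\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete CAT(0) space and $\Omega\subset\R^n$, $n\geq2$, a connected open set. A map $u:\Omega\to X$ is \emph{harmonic} if, on each ball $B\Subset\Omega$, it minimizes the energy $\int_B|\nabla u|^2$ among maps with the same trace. By the work of Gromov--Schoen \cite{GS} and Korevaar--Schoen \cite{KS}, such maps are locally Lipschitz. If $X$ is a smooth manifold, the behavior of a nonconstant $u$ near a point $x$ is described by the first nonzero term of its Taylor series. For singular targets the substitute is a \emph{tangent map}. The monotonicity of the order function in \cite{GS} shows that rescalings of $u$ about $x$ converge, along subsequences, to homogeneous harmonic maps of a fixed degree $\alpha\geq1$, the \emph{order} of $u$ at $x$. The argument does not decide whether different subsequences give the same limit. This is the question we consider.

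To compare tangent maps up to isometries of their images, we record only the distances they induce.

\begin{definition}
For $u$ nonconstant and harmonic and $x\in\Omega$, put
\[
 d_r(z,z')=\frac{d\big(u(x+rz),u(x+rz')\big)}{\big(\fint_{\p B_r(x)}d^2(u,u(x))\big)^{1/2}}.
\]
We write $\mathcal T(u,x)$ for the set of locally uniform limits of the pseudometrics $d_{r_k}$ along sequences $r_k\to0$.
\end{definition}

As the limit set of a precompact continuous curve, $\mathcal T(u,x)$ is nonempty, compact and connected. The weakest form of uniqueness asks that it be a single point.

Much is known for special targets. Maps from surfaces to trees are determined locally by their Hopf differentials, and maps between flat surfaces with cone points were analyzed by Kuwert \cite{Kuw}. For trees and any $n$, Ognibene and Velichkov \cite{OV} proved uniqueness at points of order $3/2$. For Euclidean buildings there is the regularity theory of \cite{GS}, the rectifiability theorem of Dees \cite{De}, and the description of the possible orders in two dimensions by Breiner and Dees \cite{BD}. These results depend on the low dimension of the target or on its large supply of flats. For other targets, tangent maps are used subsequence by subsequence, as in the work of Breiner--Mese \cite{BM} and Stadler \cite{St}. We are aware of neither a uniqueness theorem for general complexes nor a counterexample in any CAT(0) space.

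Our first result concerns the following targets.

\begin{definition}
A \emph{Euclidean complex} is a connected, locally finite simplicial complex, made of Euclidean simplices glued by isometries of faces and equipped with the resulting length metric.
\end{definition}

A small ball about a point $P$ of such a complex is isometric to a ball about the vertex of the tangent cone $T_PX$. We identify the two.

\begin{theorem}\label{thm:unique}
Let $X$ be a CAT(0) Euclidean complex and $u:\Omega\to X$ a nonconstant harmonic map. There is a set $\mathcal E\subset\Omega$, empty if $n=2$ and of Hausdorff dimension at most $n-3$ if $n\geq3$, with the following property. For every $x\in\Omega\setminus\mathcal E$ there are $\alpha\geq1$, $\beta>0$ and a nonconstant harmonic map $u_*:\R^n\to T_{u(x)}X$, homogeneous of degree $\alpha$, such that
\begin{equation}\label{eq:expansion}
 d\big(u(x+z),u_*(z)\big)=O\big(|z|^\alpha\,|\log|z||^{-\beta}\big)\quad\text{as } z\to0.
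\end{equation}
If $n=2$ and $X$ is finite, then $\alpha$ belongs to a set which depends only on $X$ and has no finite accumulation point.
\end{theorem}

There is no restriction on the dimension of $X$, on its links, or on the order. The expansion \eqref{eq:expansion} fixes the position of the tangent map in $T_{u(x)}X$, and it also shows that the size of $u$ at scale $r$ is comparable to $r^\alpha$.

\begin{remark}
For $n\geq3$ we do not know whether $\mathcal E$ can be nonempty.
\end{remark}

The use of a \L ojasiewicz inequality to prove uniqueness of tangent maps is due to Simon \cite{Si1}, who later applied it on slices transverse to the singular set \cite{Si2}. Almost everywhere uniqueness on the codimension two stratum is known for multi-valued Dirichlet minimizers \cite{KW} and for the thin obstacle problem \cite{CSV}. In our setting the energy is not smooth, and the two-dimensional tangent maps have no explicit classification. We use instead that the distance function of a polyhedral cone is semialgebraic. This gives a \L ojasiewicz inequality for loops, in a form that can be applied to all slices at once.

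For arbitrary CAT(0) targets, even the weakest form of uniqueness fails.

\begin{theorem}\label{thm:example}
There are a compact CAT(0) space $X$, which away from one point $o$ is a smooth Riemannian $3$-manifold with boundary, and an injective conformal harmonic map $u:\overline{B_1}\subset\R^2\to X$ with $u(0)=o$, such that
\begin{enumerate}
\item $u$ has least area among Lipschitz discs with the same boundary;
\item $\mathcal T(u,0)=\{D_\vartheta:0\leq\vartheta\leq\pi/2\}$, where
\[
 D_\vartheta(z,0)=|z|^3,\qquad D_\vartheta(z,-z)=2|z|^3\sin\vartheta .
\]
\end{enumerate}
\end{theorem}

No two of these tangent maps agree up to isometries of the image and of the domain. Along some scales the embedded disc converges to a double cover ($\vartheta=0$), while along others its two sheets stay apart. Adding dummy variables gives a harmonic map on an $n$-dimensional domain for which uniqueness fails on a set of dimension $n-2$.

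White \cite{Wh} found minimizing maps with non-unique tangent maps at a point of discontinuity, for a smooth non-analytic target. Such points do not occur under nonpositive curvature. In our example two equal decay rates are separated by an eccentricity that tends to zero and keeps changing its axis. This device was used by Kriventsov and Li \cite{KL} for harmonic functions at a boundary point of a convex domain.

If the dimension of the target is unrestricted, much more is possible. Let $\mathcal K_\alpha$ be the set of pseudometrics on $\R^2$ induced by the maps
\begin{equation}\label{eq:conical}
 re^{i\theta}\mapsto r^\alpha\gamma(\theta)\in\operatorname{Cone}(Y),
\end{equation}
where $Y$ is a complete CAT(1) space and $\gamma:\R/2\pi\mathbb Z\to Y$ is a local geodesic of speed $\alpha$. We give $\mathcal K_\alpha$ the topology of locally uniform convergence.

\begin{theorem}\label{thm:any}
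Every nonempty compact connected subset of $\mathcal K_\alpha$ equals $\mathcal T(u,0)$ for some conformal harmonic map $u$ from $\R^2$ to a complete CAT(0) cone.
\end{theorem}

Results of this kind were proved by Kiselman \cite{Ki} for plurisubharmonic functions and by Colding and Naber \cite{CoN} for Ricci limit spaces.

Section \ref{sec:loops} contains the facts about cones that we need and the inequality for loops. Theorem \ref{thm:unique} is proved in Section \ref{sec:proof}, and Theorems \ref{thm:example} and \ref{thm:any} in Section \ref{sec:examples}. The frequency identities are derived in Appendix \ref{app}.

\section{Polyhedral cones and a \L ojasiewicz inequality for loops}\label{sec:loops}

In this section $\CC$ is a CAT(0) cone over a finite piecewise spherical simplicial complex. Its vertex is $o$, we write $|p|=d(o,p)$, and $\lambda p$ is the dilation of $p$ by $\lambda\geq0$.

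\subsection{Cones and harmonic maps into them}

Let $[p,w]_s$ be the point a fraction $s$ of the way along the geodesic from $p$ to $w$. In every CAT(0) space (see \cite[Section 2.1]{KS}),
\begin{gather}
 d([p,w]_s,[p',w']_s)\leq(1-s)\,d(p,p')+s\,d(w,w'),\label{eq:convex}\\
 d^2(p,w')+d^2(p',w)-d^2(p,w)-d^2(p',w')\leq2\,d(p,p')\,d(w,w').\label{eq:quad}
\end{gather}
If $c_0,c_1$ are Lipschitz curves and $c=[c_0,c_1]_{1/2}$, then \cite[Section 2.2]{KS}
\begin{equation}\label{eq:midpoint}
 \int|c'|^2\leq\frac12\int|c_0'|^2+\frac12\int|c_1'|^2-\frac14\int\big|\big(d(c_0,c_1)\big)'\big|^2 .
\end{equation}
In a cone, the points $o,p,w$ lie in an isometrically embedded planar sector or line. Hence
\begin{equation}\label{eq:cone}
 |[p,w]_s|^2=(1-s)|p|^2+s|w|^2-s(1-s)\,d^2(p,w).
\end{equation}

We realize $\CC$ as a union of faces of a coordinate orthant, each face carrying its own Euclidean inner product. The distance $d$ is then bi-Lipschitz to the ambient one. By Bridson's theorem \cite[I.7.28]{BH}, applied to the link, there is a uniform bound on the number of straight segments, each in a closed face, needed to form a geodesic of $\CC$. So $d$ is a minimum over broken lines with boundedly many vertices, and the Tarski--Seidenberg theorem shows that
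\begin{equation}\label{eq:semialg}
 d:\CC\times\CC\to\R\ \text{ is semialgebraic.}
\end{equation}

If $w$ is a Lipschitz map into $\CC$, then almost every $x$ is a point of differentiability and a density point of the preimage of an open face. At such a point $w(x),\p_1w(x),\dots,\p_nw(x)$ lie in the span of that face. Norms and inner products of these vectors are taken there. In particular the energy density is $\sum_i|\p_iw|^2$, and the product rule holds for $\lambda(x)w(x)$.

We use two facts about harmonic maps into CAT(0) spaces \cite[Section 2.4]{KS}. The Lipschitz constant on a smaller ball is bounded in terms of the energy on a larger one, and $d^2(u,\tilde u)$ is subharmonic when $u$ and $\tilde u$ are harmonic.

For a harmonic map $u\not\equiv o$ from a ball to $\CC$, define
\[
 H(x,r)=\int_{\p B_r(x)}|u|^2,\qquad N(x,r)=\frac{r\int_{B_r(x)}|\nabla u|^2}{H(x,r)} .
\]

\begin{lemma}\label{lem:freq}
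We have $H>0$, the function $N(x,\cdot)$ is nondecreasing, and $N(x,0+)\geq1$ if $u(x)=o$. For every $\alpha$ and almost every $r$,
\begin{gather}
 r\,\p_r\log\big(r^{1-n}H\big)=2N,\label{eq:H}\\
 \int_{\p B_r(x)}|r\p_ru-\alpha u|^2=H\Big(\frac r2\,\p_rN+(N-\alpha)^2\Big).\label{eq:pinch}
\end{gather}
\end{lemma}

This is the computation of \cite{GS} in the case of a conical target; see Appendix \ref{app}.

\subsection{The inequality for loops}

Fix $\alpha\geq1$. For a Lipschitz loop $c:\R/2\pi\mathbb Z\to\CC$ let
\[
 F(c)=\int_0^{2\pi}\big(|c'|^2-\alpha^2|c|^2\big)\,d\theta,\qquad \|c\|=\max|c| .
\]
The next lemma replaces each loop by a better one, in a Lipschitz way, so that the gain in $F$ controls $F$ itself.

\begin{lemma}\label{lem:loj}
There are $q_0\in(\frac12,1)$ and $L$, depending only on $\CC$ and $\alpha$, and a map $Q$ from Lipschitz loops to Lipschitz loops which commutes with dilations, such that
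\begin{equation}\label{eq:Qlip}
 \max d(Qc,Q\tilde c)\leq L\max d(c,\tilde c),\qquad |(Qc)'|\leq L\|c\|,
\end{equation}
and such that $G(c):=F(c)-F(Qc)$ satisfies
\begin{gather}
 2\alpha^2\int d^2(c,Qc)\leq G(c),\label{eq:gain}\\
 |F(c)|\leq G(c)+L\,\|c\|^{2-2q_0}\,G(c)^{q_0}.\label{eq:loj}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Reduction to finitely many points.} Choose an integer $m$ so that $h=2\pi/m$ satisfies $\alpha h\leq\pi/3$. Give $\CC^m$ the product metric; it is again a CAT(0) cone. For $p=(p_i)_{i\in\mathbb Z/m}\in\CC^m$ define a loop $Ip$ by
\[
 Ip(ih+\theta)=(A+B)\,[p_i,p_{i+1}]_{B/(A+B)},\qquad
 A=\frac{\sin\alpha(h-\theta)}{\sin\alpha h},\quad B=\frac{\sin\alpha\theta}{\sin\alpha h},
\]
for $0\leq\theta\leq h$. In the sector or line spanned by $p_i$ and $p_{i+1}$ this is $Ap_i+Bp_{i+1}$, which solves $c''+\alpha^2c=0$. Therefore
\[
 \Phi(p):=F(Ip)=\frac{\alpha}{\sin\alpha h}\sum_id^2(p_i,p_{i+1})-\Lambda|p|^2,
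 \qquad\Lambda=2\alpha\tan\frac{\alpha h}2\leq2\alpha^2h .
\]
Since $1\leq A+B\leq2$, it follows from \eqref{eq:convex} that
\begin{equation}\label{eq:Ilip}
 \max d(Ip,Ip')\leq2\,d(p,p'),\qquad\int d^2(Ip,Ip')\leq8h\,d^2(p,p').
\end{equation}

The loop $Ip$ minimizes $F$ among loops with $c(ih)=p_i$ for all $i$. To see this on one arc, send $w\in\CC$ to the point of the plane with polar coordinates $(|w|,\angle_o(p_i,w))$, using any fixed ray in place of $p_i$ if $p_i=o$. This map is $1$-Lipschitz, and it preserves norms and the distance from $p_i$ to $p_{i+1}$. The assertion thus reduces to the planar one, which holds because $\alpha h<\pi$.

Given $c$, let $p_i=c(ih)$ and $g=d(c,Ip)$. Compare $Ip$ with $[c,Ip]_{1/2}$, using \eqref{eq:midpoint} and \eqref{eq:cone}. As $g$ vanishes at the points $ih$, Wirtinger's inequality gives
\begin{equation}\label{eq:broken}
 F(c)-\Phi(p)\geq\frac12\int\big(|g'|^2-\alpha^2g^2\big)\geq4\alpha^2\int d^2(c,Ip).
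\end{equation}

\emph{Definition of $Q$.} Put $K=32\alpha^2h\geq2\Lambda$. By \eqref{eq:convex} and \eqref{eq:cone}, the function $\Phi_p=\Phi+Kd^2(\cdot,p)$ is strongly convex on $\CC^m$. It has a unique minimizer $Jp$, and
\[
 \Phi_p(w)\geq\Phi_p(Jp)+(K-\Lambda)\,d^2(w,Jp).
\]
Add this inequality for $(p,w)=(p,Jp')$ and for $(p',Jp)$, and apply \eqref{eq:quad}. The result is
\[
 d(Jp,Jp')\leq\frac K{K-\Lambda}\,d(p,p')\leq2\,d(p,p').
\]
Also $J$ commutes with dilations, so $|Jp|\leq2|p|$. We set
\[
 Qc=I(Jp),\qquad p_i=c(ih).
\]
Then \eqref{eq:Qlip} holds. Write $\psi(p)=d(p,Jp)$. From $\Phi_p(Jp)\leq\Phi_p(p)$ and \eqref{eq:broken},
\begin{equation}\label{eq:Glower}
 G(c)\geq4\alpha^2\int d^2(c,Ip)+K\psi(p)^2 .
\end{equation}
By \eqref{eq:Ilip} the last term is at least $4\alpha^2\int d^2(Ip,Qc)$. This proves \eqref{eq:gain}.

\emph{Proof of \eqref{eq:loj}.} We have $|F(c)|\leq G(c)+|\Phi(Jp)|$. By \eqref{eq:Glower} and homogeneity, it suffices to prove that
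\begin{equation}\label{eq:finite}
 \phi(p):=|\Phi(Jp)|\leq C\psi(p)^{2q_0}\qquad\text{when }|p|=1 .
\end{equation}
We follow the curve selection argument of Kurdyka \cite{Kur}; see also \cite{BDL}. The minimality of $Jp$ and the triangle inequality give
\begin{equation}\label{eq:slope}
 \Phi(w)\geq\Phi(Jp)-2K\psi(p)\,d(w,Jp)-Kd^2(w,Jp)\qquad\text{for all }w.
\end{equation}
Taking $w=\lambda Jp$ and letting $\lambda\to1$ from either side, we get $\phi\leq2K\psi$ on $\{|p|=1\}$. Since $\phi$ is bounded there, \eqref{eq:finite} holds with any exponent on each set $\{\phi\geq s_0\}$, $s_0>0$.

By \eqref{eq:semialg}, the maps $J,\phi,\psi$ are semialgebraic. So the set of values of $\phi$ on $\{|p|=1\}$ either misses an interval $(0,s_0)$, and we are done, or contains one. In the second case choose $p(s)$, semialgebraically in $s\in(0,s_0)$, to minimize $\psi$ on $\{|p|=1,\ \phi=s\}$. The curve $w(s)=Jp(s)$ is bounded and semialgebraic, and hence has a Puiseux expansion at $0$ (see \cite{BCR} for these facts). After decreasing $s_0$, it is $C^1$, it satisfies $|w'(s)|\leq Cs^{\kappa-1}$ for some $\kappa\in(0,\frac12)$, and $\Phi(w(s))=\pm s$ with a fixed sign. Insert $p=p(s)$ and $w=w(s\mp\eps)$ in \eqref{eq:slope} and let $\eps\searrow0$:
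\[
 1\leq C\psi(p(s))\,s^{\kappa-1}.
\]
By the choice of $p(s)$, this is \eqref{eq:finite} with $2q_0=1/(1-\kappa)$.
\end{proof}

\section{Proof of Theorem \ref{thm:unique}}\label{sec:proof}

We keep the cone $\CC$ of Section \ref{sec:loops}. Points $x_0,\dots,x_{n-2}\in B_r(x_0)$ are called \emph{$\gamma$-independent at scale $r$} if each $x_i$, $i\geq1$, has distance at least $\gamma r$ from the affine span of the preceding ones. When $n=2$ there is one point and no condition. Given $\alpha$, set
\[
 \Delta(x,r)=N(x,6r)-N(x,5r)+\big(N(x,6r)-\alpha\big)^2 .
\]
The main estimate is the following. What matters in it is that $q>\frac12$.

\begin{proposition}\label{prop:key}
For every $\alpha\geq1$ there is $q=q(\CC,\alpha)\in(\frac12,1)$ with the following property. Let $u\not\equiv o$ be a harmonic map into $\CC$, defined on a ball containing $\overline{B_{10r}(x_0)}$, with $N(x_0,10r)\leq\alpha+1$. If $x_0,\dots,x_{n-2}$ are $\gamma$-independent at scale $r$, then
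\[
 |N(x_0,r)-\alpha|\leq C_0\Big(\sum_{i=0}^{n-2}\Delta(x_i,r)\Big)^q,\qquad C_0=C_0(n,\CC,\alpha,\gamma).
\]
\end{proposition}

We first derive the theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:unique}]
In Steps 1--3, $u:B_{20}\to\CC$ is harmonic and not identically $o$. We show that the estimate
\begin{equation}\label{eq:decay}
 N(x,r)-N(x,0+)=O(|\log r|^{-b})\quad\text{for some }b>1
\end{equation}
holds at all $x\in u^{-1}(o)\cap B_{1/4}$ outside a set as in the theorem, and that it implies \eqref{eq:expansion}.

\smallskip\noindent\textbf{Step 1: a covering.}
We sort points according to their bad scales, as in the quantitative stratification of Cheeger and Naber \cite{ChN}. Let $n\geq3$. Any set of diameter less than $r$ is a union of at most $c_n\gamma^{-n}$ sets of diameter less than $\gamma r$. If the set contains no $\gamma$-independent points at scale $r$, it lies within $\gamma r$ of an $(n-3)$-plane, and $c_n\gamma^{3-n}$ sets suffice. Fix $s>s'>n-3$, and choose $\gamma\leq\frac1{10}$ and an integer $M\geq2$ with
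\[
 2c_n\gamma^{3-n}\leq\gamma^{-s'},\qquad s'+6/M<s .
\]
If $n=2$, take $\gamma=\frac1{10}$ and $M=2$. Put $r_k=\gamma^k$ and $T_j=M^j$.

Fix $\alpha\geq1$. For integers $0\leq\ell\leq T_j$, let $A_{j,\ell}$ be the set of $x\in B_{1/4}$ such that
\begin{align}
 |N(x,r)-\alpha|&\leq2^{-\ell}&&\text{for all }r\leq10r_{T_j},\label{eq:A1}\\
 |N(x,r_k)-\alpha|&>C_0\big(n(2^{1-\ell}T_j^{-1}+4^{-\ell})\big)^q&&\text{for all }k\in[T_j,T_{j+1}).\label{eq:A2}
\end{align}
Call $k\in[T_j,T_{j+1})$ \emph{bad} for $x\in A_{j,\ell}$ if $N(x,6r_k)-N(x,5r_k)>2^{1-\ell}/T_j$. By \eqref{eq:A1} and monotonicity, each $x$ has fewer than $T_j$ bad indices. Divide $A_{j,\ell}$ into at most $2^{T_{j+1}}$ classes, on each of which the set of bad indices is constant. If $k\in[T_j,T_{j+1})$ is not bad for a class, then the class contains no $\gamma$-independent points at scale $r_k$, since Proposition \ref{prop:key} would contradict \eqref{eq:A2}.

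For $n=2$ this means that $A_{j,\ell}$ is empty. For $n\geq3$, subdivide each class successively at the scales $r_0,r_1,\dots,r_{T_{j+1}-1}$. At most $2T_j$ of these steps need the larger number $c_n\gamma^{-n}$. So $A_{j,\ell}$ is covered by at most
\[
 (2c_n\gamma^{3-n})^{T_{j+1}}\gamma^{-6T_j}\leq\gamma^{-(s'+6/M)T_{j+1}}
\]
sets of diameter less than $\gamma^{T_{j+1}}$. Let $E_\alpha$ be the set of points that belong to $\bigcup_\ell A_{j,\ell}$ for infinitely many $j$. Since $\sum_j(T_j+1)\gamma^{(s-s'-6/M)T_{j+1}}<\infty$, we have $\mathcal H^s(E_\alpha)=0$.

\smallskip\noindent\textbf{Step 2: decay of the frequency.}
Let $x\in B_{1/4}\setminus E_\alpha$ satisfy $|N(x,0+)-\alpha|<\eps_\alpha$, where $\eps_\alpha\in(0,1)$ is chosen below. Define
\[
 e_j=\max\Big\{2^{-T_j},\ \sup_{r\leq10r_{T_j}}|N(x,r)-\alpha|\Big\}.
\]
For large $j$ there is $\ell\in[0,T_j]$ with $e_j\leq2^{-\ell}\leq2e_j$, and $x\notin A_{j,\ell}$. As \eqref{eq:A1} holds, \eqref{eq:A2} must fail. Thus for some $k\in[T_j,T_{j+1})$,
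\begin{equation}\label{eq:onescale}
 |N(x,r_k)-\alpha|\leq C_1\big(e_jT_j^{-1}+e_j^2\big)^q,\qquad C_1=C_1(n,\CC,\alpha,\gamma).
\end{equation}
Letting $j\to\infty$, we see that $e=|N(x,0+)-\alpha|$ satisfies $e\leq C_1e^{2q}$. Since $2q>1$, we can choose $\eps_\alpha$ with $C_1\eps_\alpha^{2q-1}<1$. Then $N(x,0+)=\alpha$ and $e_j\to0$.

Now $N(x,\cdot)-\alpha$ is nonnegative and nondecreasing, and $10r_{T_{j+1}}\leq r_k$. Put $b=q/(1-q)>1$. By \eqref{eq:onescale} and Young's inequality, for large $j$,
\[
 e_{j+1}\leq2^{-T_{j+1}}+C_1e_j^qT_j^{-q}+C_1e_j^{2q}\leq\tfrac12M^{-b}e_j+CT_j^{-b}.
\]
Hence $T_j^be_j$ is bounded, which is \eqref{eq:decay}.

Countably many of the intervals $(\alpha-\eps_\alpha,\alpha+\eps_\alpha)$ cover $[1,\infty)$. So the set of $x\in u^{-1}(o)\cap B_{1/4}$ where \eqref{eq:decay} fails is empty if $n=2$, and is $\mathcal H^s$-null for every $s>n-3$ if $n\geq3$. When $n=2$ we have also shown that $N(x,0+)$ never lies in the punctured $\eps_\alpha$-neighborhood of $\alpha$. As $\eps_\alpha$ does not depend on $u$, the possible values of $N(x,0+)$ have no finite accumulation point.

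\smallskip\noindent\textbf{Step 3: the expansion.}
Suppose that $u(x)=o$ and \eqref{eq:decay} holds. Put $\alpha=N(x,0+)$ and $u_t(z)=e^{\alpha t}u(x+e^{-t}z)$. By \eqref{eq:H} and $b>1$, the quantity $\int_{\p B_1}|u_t|^2$ has a finite positive limit as $t\to\infty$. Then \eqref{eq:pinch} gives, for large $T$,
\[
 \int_T^{2T}\!\!\int_{\p B_1}|\p_tu_t|^2\,dt\leq C\big(T^{-b}+T^{1-2b}\big)\leq CT^{-b}.
\]
Apply the Cauchy--Schwarz inequality on each interval $[2^iT,2^{i+1}T]$ and sum. With $\beta=(b-1)/2$,
\[
 \|d(u_t,u_{t'})\|_{L^2(\p B_1)}\leq CT^{-\beta}\qquad\text{for }t,t'\geq T .
\]
Since $d^2(u_t,u_{t'})$ is subharmonic, the same bound holds uniformly on $B_{1/2}$. So $u_t$ converges to a harmonic map $u_*$. The limit is homogeneous of degree $\alpha$, because the whole family converges, and it is not identically $o$. This gives \eqref{eq:expansion}.

\smallskip\noindent\textbf{Step 4: general complexes.}
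Let $\Sigma$ be an open $k$-simplex of $X$. Near each point of $\Sigma$, the space $X$ is isometric to a ball in $\R^k\times\CC$, where $\CC$ is the cone over the link of $\Sigma$ and $\Sigma$ corresponds to $\R^k\times\{o\}$ \cite[Chapters I.7 and II.5]{BH}. So $u^{-1}(\Sigma)$ is covered by countably many balls $B$ such that, on the concentric ball $80B$, we have $u=(u^1,u^2)$ with $u^1$ a harmonic function into $\R^k$ and $u^2$ a harmonic map into $\CC$.

By analyticity and Lemma \ref{lem:freq}, $u$ cannot be constant on an open subset of $\Omega$. If $u^2\equiv o$ on $80B$, then \eqref{eq:expansion} is Taylor's theorem for $u^1$. Otherwise Steps 1--3 give an expansion of $u^2$ at all points of $B\cap u^{-1}(\Sigma)$ outside a set of the required size. We combine it with the Taylor expansion of $u^1$ and keep the terms of lowest degree. There are countably many simplices, so the first assertion follows. The assertion about orders follows from the end of Step 2.
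\end{proof}

It remains to prove Proposition \ref{prop:key}. By translating and dilating we assume $x_0=0$, $r=1$ and $H(0,1)=1$. Constants may depend on $n,\CC,\alpha,\gamma$. By \eqref{eq:H} and the Lipschitz estimate,
\begin{equation}\label{eq:bounded}
 |u|+|\nabla u|\leq C\quad\text{in }B_8 .
\end{equation}
Since $N(0,1)\leq\alpha+1$, we may assume that $\sum_i\Delta(x_i,1)<\frac14$. Let $\delta\in(0,\frac12)$ be any number with $\sum_i\Delta(x_i,1)\leq\delta^2$. We use coordinates $x=(\rho e^{i\theta},y)\in\R^2\times\R^{n-2}$ in which the $x_i$ span $\{\rho=0\}$. For $n=2$ the variable $y$ is absent. We write
\[
 a[w]=\rho\,\p_\rho w-\alpha w=\rho^{\alpha+1}\p_\rho(\rho^{-\alpha}w),\qquad d\nu=\rho^{-1}\,d\rho\,dy .
\]
Expanding $|a[w]|^2$ shows that every Lipschitz map $w$ into $\CC$ satisfies
\begin{equation}\label{eq:split}
 |\nabla w|^2=\frac{|\p_\theta w|^2-\alpha^2|w|^2}{\rho^2}+\frac{|a[w]|^2}{\rho^2}+|\nabla_yw|^2
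 +\alpha\operatorname{div}\Big(\frac{|w|^2}{\rho}\,\nabla\rho\Big)
\end{equation}
almost everywhere in $\{\rho>0\}$.

\subsection{Approximate symmetry}

Let $g_i(x)=|(x-x_i)\cdot\nabla u-\alpha u|$. On $B_6(x_i)$, the function $g_i^2$ is the bounded almost everywhere limit, as $\lambda\searrow1$, of
\[
 (\lambda-1)^{-2}\,d^2\big(u(x),\lambda^{-\alpha}u(x_i+\lambda(x-x_i))\big).
\]
These functions are subharmonic, since both maps are harmonic. Majorize them by their Poisson integrals over the spheres about $x_i$ with radii in $(5,6)$, average over the radius, and pass to the limit. By \eqref{eq:pinch} and \eqref{eq:bounded},
\[
 \operatorname*{ess\,sup}_{B_4(x_i)}g_i^2\leq C\int_{B_6(x_i)\setminus B_5(x_i)}g_i^2\leq C\delta^2 .
\]
In $B_3$ it follows that $|x_i\cdot\nabla u|\leq g_0+g_i\leq C\delta$. The $\gamma$-independence of the $x_i$ then bounds $\nabla_yu$, and the bound on $g_0$ controls $a[u]$:
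\begin{equation}\label{eq:symmetry}
 |\nabla_yu|+|a[u]|\leq C\delta\quad\text{a.e. in }B_3 .
\end{equation}
As $\alpha u=\rho\,\p_\rho u-a[u]$, we also get
\begin{equation}\label{eq:axis}
 |u|\leq C\delta\quad\text{in }B_3\cap\{\rho\leq\delta\}.
\end{equation}

\subsection{A competitor}

Consider the loops $c=c_{\rho,y}$ given by $c_{\rho,y}(\theta)=u(\rho e^{i\theta},y)$, and the parameter sets
\[
 U=\{\delta\leq\rho\leq1,\ |y|\leq1\},\qquad U'=\{\delta/2<\rho<2,\ |y|<2\}.
\]
Note that $\nu(U')\leq C|\log\delta|$. We claim that
\begin{equation}\label{eq:smallgain}
 \int_UG(c_{\rho,y})\,d\nu\leq C\delta^2|\log\delta| .
\end{equation}

Choose $\zeta\in C_c^\infty(U')$ with $0\leq\zeta\leq1$, $\zeta=1$ on $U$, and $|\rho\,\p_\rho\zeta|+|\nabla_y\zeta|\leq C$. For a small constant $\eps$ let $\eta=\eps\zeta^2$, so that $|\rho\,\p_\rho\eta|^2+|\nabla_y\eta|^2\leq C\eps\eta$. Define
\[
 w(\rho e^{i\theta},y)=\big[c_{\rho,y}(\theta),\,Qc_{\rho,y}(\theta)\big]_{\eta(\rho,y)} .
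\]
By \eqref{eq:Qlip} and \eqref{eq:convex}, $w$ is Lipschitz, and it equals $u$ where $\eta=0$. By \eqref{eq:convex}, \eqref{eq:cone} and \eqref{eq:gain}, its loops $w_{\rho,y}$ satisfy
\begin{equation}\label{eq:Fw}
 F(w_{\rho,y})\leq(1-\eta)F(c)+\eta F(Qc)+\alpha^2\eta\int d^2(c,Qc)\leq F(c)-\tfrac12\eta\,G(c).
\end{equation}
Both $Q$ and geodesic interpolation commute with dilations, so $\rho^{-\alpha}w$ is obtained from $\rho^{-\alpha}u$ by the same formula. The bounds \eqref{eq:symmetry} are uniform in $\theta$. Hence \eqref{eq:Qlip} and \eqref{eq:convex} give
\begin{equation}\label{eq:aw}
 |a[w]|^2+|\nabla_yw|^2\leq C\delta^2+C\eps\eta\,d^2\big(c(\theta),Qc(\theta)\big).
\end{equation}

Integrate \eqref{eq:split} for $u$ and for $w$ over $\{(\rho,y)\in U'\}$. The divergence terms have equal integrals. As $u$ minimizes energy, \eqref{eq:Fw}, \eqref{eq:aw} and \eqref{eq:gain} yield
\[
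 \frac12\int_{U'}\eta\,G(c)\,d\nu
 \leq\int_{U'}\int_0^{2\pi}\big(|a[w]|^2+\rho^2|\nabla_yw|^2\big)\,d\theta\,d\nu
 \leq C\delta^2|\log\delta|+C\eps\int_{U'}\eta\,G(c)\,d\nu .
\]
Here $C$ does not depend on $\eps$. Choosing $C\eps\leq\frac14$ proves \eqref{eq:smallgain}.

\subsection{Conclusion of the proof of Proposition \ref{prop:key}}

By \eqref{eq:loj}, \eqref{eq:bounded}, \eqref{eq:smallgain} and H\"older's inequality,
\begin{equation}\label{eq:Fsmall}
 \int_U|F(c_{\rho,y})|\,d\nu\leq C\delta^{2q_0}|\log\delta| .
\end{equation}
Now integrate \eqref{eq:split} for $u$ over $B_1\cap\{\rho>\delta\}$. The first term on the right is bounded by \eqref{eq:Fsmall}. The next two contribute $O(\delta^2|\log\delta|)$, by \eqref{eq:symmetry}. The normal component of $\rho^{-1}\nabla\rho$ on $\p B_1$ equals $1$, so by \eqref{eq:axis} the divergence term contributes $\alpha H(0,1)+O(\delta^2)$. Finally, the energy in $B_1\cap\{\rho\leq\delta\}$ is $O(\delta^2)$, by \eqref{eq:bounded}. Since $H(0,1)=1$, we obtain
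\[
 |N(0,1)-\alpha|\leq C\delta^{2q_0}|\log\delta| .
\]
The proposition follows, with any fixed $q\in(\frac12,q_0)$.\qed

\section{Non-uniqueness of tangent maps}\label{sec:examples}

The target in Theorem \ref{thm:example} is a perturbation of the cone over a flat Klein bottle. The Klein bottle carries a one-parameter family of closed geodesics of equal length, and the perturbation moves the disc back and forth along this family.

\subsection{Setup}

Write points of the plane as $\xi=\varrho(\cos\vartheta,\sin\vartheta)$, and let $t=\log(1/\varrho)$. For small $\varrho>0$ define
\[
 \Psi(t)=t^{1/4}\sin(\log t),\qquad g=t^{-1/2}+\Psi'(t)\cos2\vartheta,\qquad
 S=\tfrac32\varrho^2(1+g),\qquad f=|\nabla S| .
\]
Set $S(0)=f(0)=0$. Both functions are even in $\xi_2$.

\begin{lemma}\label{lem:convex}
On a small closed disc $V$ centered at $0$, the function $f$ is convex and Lipschitz, and $f\geq3\varrho$. Moreover $f/\varrho\to3$ as $\varrho\to0$.
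\end{lemma}

\begin{proof}
We have $f=3\varrho\,m(t,\vartheta)$, where
\[
 m=\Big(\big(1+g-\tfrac12g_t\big)^2+\tfrac14g_\vartheta^2\Big)^{1/2}=1+t^{-1/2}+R,
 \qquad\p_t^k\p_\vartheta^lR=O(t^{-3/4-k}).
\]
This gives all the assertions except convexity. In the polar orthonormal frame,
\[
 \frac\varrho3\,D^2f=
 \begin{pmatrix}m_{tt}-m_t&-m_{t\vartheta}\\-m_{t\vartheta}&m-m_t+m_{\vartheta\vartheta}\end{pmatrix}
 =\begin{pmatrix}\frac12t^{-3/2}+O(t^{-7/4})&O(t^{-7/4})\\O(t^{-7/4})&1+o(1)\end{pmatrix},
\]
which is positive definite for large $t$. So $f$ is convex on segments that miss $0$, and by continuity on all segments.
\end{proof}

\subsection{The target}

Let $\widetilde X$ be $V\times\R$ with the length metric
\[
 |d\xi|^2+f(\xi)^2\,d\varphi^2,
\]
the line $\{\xi=0\}$ being collapsed to a point $o$. A warped product with complete CAT(0) base, fiber $\R$, and a nonnegative convex Lipschitz warping function is CAT(0), by a theorem of Alexander and Bishop \cite{AB}. Thus $\widetilde X$ is CAT(0). Let $X$ be its quotient by the group generated by the isometry
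\[
 \iota(\xi_1,\xi_2,\varphi)=(\xi_1,-\xi_2,\varphi+\pi).
\]
Then $X$ is a compact geodesic space, and $\varrho$ is the distance to $o$. Away from $o$ the projection $\widetilde X\to X$ is a Riemannian covering.

\begin{lemma}
The space $X$ is CAT(0).
\end{lemma}

\begin{proof}
Consider a path in $\widetilde X\setminus\{o\}$ along which $\varphi$ changes by at least $\pi/3$. Since $f\geq3\varrho$, developing the path in the plane with polar coordinates $(\varrho,3\varphi)$ shows that it is longer than the path through $o$ with the same endpoints. So $\varphi$ changes by less than $\pi/3$ along any geodesic that misses $o$.

Lifts of minimizing geodesics of $X$ are minimizing. If a geodesic triangle in $X$ misses $o$, then $\varphi$ changes by less than $\pi$ along its lift, so the lift is closed. If the triangle meets $o$, we lift it starting from $o$, and the lift is closed because $o$ has only one preimage. Every triangle of $X$ is therefore the image, under a $1$-Lipschitz map, of a triangle of $\widetilde X$ with the same side lengths. The CAT(0) inequality passes to the image.
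\end{proof}

\subsection{The disc}

Let $\xi(s)$, $s\leq0$, solve $\dot\xi=\nabla S(\xi)$, where $\xi(0)$ is close to $0$ and lies in the open first quadrant. In polar coordinates,
\begin{equation}\label{eq:flow}
 \dot\varrho=3\varrho\big(1+g-\tfrac12g_t\big),\qquad\dot\vartheta=-3\Psi'(t)\sin2\vartheta .
\end{equation}
So $\vartheta$ stays in $(0,\pi/2)$, and $\varrho$ decreases to $0$ as $s\to-\infty$. Define $u:\overline{B_1}\to X$ by
\[
 u(e^{s+i\theta})=(\xi(s),\theta)\ \bmod\iota,\qquad u(0)=o .
\]
This is well defined because $\iota^2$ is translation by $2\pi$ in $\varphi$. It is injective because $\varrho$ is strictly monotone and $\xi_2>0$. It is conformal because $\p_su\perp\p_\theta u$ and both have length $f$. It is Lipschitz because $\varrho=e^{(3+o(1))s}$. Moreover
\begin{equation}\label{eq:area}
 \frac12\int_{B_1}|\nabla u|^2=\operatorname{Area}(u)=2\pi\int_{-\infty}^0|\nabla S(\xi(s))|^2\,ds=2\pi S(\xi(0)).
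\end{equation}

We prove minimality by calibration. Let $\chi$ be smooth, vanish near $0$, and satisfy $0\leq\chi'\leq1$. The form $\omega=\chi(S)\,d\varphi$ descends to $X$ and vanishes near $o$, and $|d\omega|\leq|\nabla S|/f=1$. Let $w$ be a $W^{1,2}$ map with the same trace as $u$, or a Lipschitz disc with the same oriented boundary curve. By Stokes' theorem,
\[
 2\pi\chi\big(S(\xi(0))\big)=\int_{B_1}w^*d\omega\leq\operatorname{Area}(w)\leq\frac12\int_{B_1}|\nabla w|^2 .
\]
(For Sobolev maps, write $\omega=\sum h_i\,dk_i$ with finitely many smooth functions vanishing near $o$, and use that the integral of a Jacobian depends only on the traces.) Let $\chi$ tend to the identity on $[0,\infty)$ and compare with \eqref{eq:area}. It follows that $u$ is harmonic and has least area.

\subsection{Conclusion of the proof of Theorem \ref{thm:example}}

By Lemma \ref{lem:convex}, distances near $o$ agree, up to a factor tending to $1$, with those for the warping function $3\varrho$. The latter space is the cone over the flat Klein bottle
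\[
 \big(\R/2\pi\mathbb Z\times\R,\ d\vartheta^2+9\,d\varphi^2\big)\big/\big((\vartheta,\varphi)\sim(-\vartheta,\varphi+\pi)\big).
\]
By \eqref{eq:flow}, as $s\to-\infty$ we have $\varrho(s+\sigma)/\varrho(s)\to e^{3\sigma}$ and $\vartheta(s+\sigma)-\vartheta(s)\to0$, locally uniformly in $\sigma$. Therefore, if $s_k\to-\infty$ and $\vartheta(s_k)\to\vartheta$, then $d_{\exp(s_k)}$ converges to the pseudometric $D_\vartheta$ induced by the map $re^{i\theta}\mapsto r^3(\vartheta,\theta)$ into this cone. For $0\leq\vartheta\leq\pi/2$, the points $(\vartheta,\theta)$ and $(\vartheta,\theta+\pi)\sim(-\vartheta,\theta)$ are at distance $2\vartheta$ in the Klein bottle. Hence $D_\vartheta(z,-z)=2|z|^3\sin\vartheta$.

It remains to find the limit points of $\vartheta(s)$. With $t$ as the parameter, \eqref{eq:flow} gives
\[
 \frac d{dt}\log\tan\vartheta=\frac{2\Psi'(t)}{1+g-\frac12g_t}=2\Psi'(t)+O(t^{-5/4}).
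\]
So $\log\tan\vartheta=2t^{1/4}\sin(\log t)+O(1)$, which is unbounded above and below. By continuity, every point of $[0,\pi/2]$ is a limit point.\qed

\subsection{Proof of Theorem \ref{thm:any}}

First note that every map $v$ of the form \eqref{eq:conical} is conformal and harmonic. Near a point other than $0$, it is a branch of $z^\alpha$ with values in a convex flat sector, so it minimizes energy there. If $w$ is the minimizer on a disc with the same trace as $v$, then $d^2(v,w)$ is bounded, has zero trace, and is subharmonic away from $0$. So $v=w$.

Let $\mathcal K\subset\mathcal K_\alpha$ be nonempty, compact and connected. For each $k$ there is a finite $1/k$-dense chain in $\mathcal K$, with steps of size at most $1/k$, that starts and ends at a fixed base point. Concatenating these chains gives a sequence $(D^j)$ whose limit set is $\mathcal K$ and whose steps tend to $0$. Let $D^j$ be induced by $\gamma_j$ in $Y_j$.

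Put $\lambda_j=1+1/j$. The dilated space $\lambda_jY_j$ is CAT(1), and $\gamma_j$ has speed $\alpha\lambda_j$ in it. Thus
\[
 v_j(re^{i\theta})=r^{\alpha\lambda_j}\gamma_j(\theta)\in\operatorname{Cone}(\lambda_jY_j)
\]
is conformal and harmonic. By the formula for distances in a cone, the pseudometric $\widehat D^j$ induced by $v_j$ satisfies $\widehat D^j-D^j\to0$ locally uniformly.

The numbers $\kappa_j=2\alpha(\lambda_j-\lambda_{j+1})$ are positive and decreasing. Define
\[
 t_0=0,\quad t_j=t_{j-1}+j/\kappa_j,\qquad c_1=1,\quad c_{j+1}=c_je^{-\kappa_jt_j/2}.
\]
Then $\sum c_j^2<\infty$. So $u=(c_jv_j)_{j\geq1}$ is a locally Lipschitz conformal map into the $\ell^2$-product of the cones, which is a complete CAT(0) cone. The energy of $u$ is the sum of the energies of its components, and the energy of a competitor is at least the corresponding sum. Hence $u$ is harmonic. At the origin, for $r=e^{-t}$,
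\[
 d_r^2=\frac{\sum_iw_i(t)\,(\widehat D^i)^2}{\sum_iw_i(t)},\qquad
 w_i(t)=c_i^2e^{-2\alpha\lambda_it},\qquad\frac{w_{i+1}(t)}{w_i(t)}=e^{\kappa_i(t-t_i)} .
\]
For $t\in[t_{j-1},t_j]$, the last ratio is at most $e^{-i}$ when $i\geq j+1$, and at least $e^{j-1}$ when $i\leq j-2$. So all but a fraction $O(e^{-j})$ of the weight is carried by $i\in\{j-1,j,j+1\}$. Consequently $d_r-D^j\to0$ locally uniformly as $j\to\infty$, uniformly for such $t$. This proves that $\mathcal T(u,0)=\mathcal K$.\qed

\appendix
\section{The frequency of harmonic maps into cones}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:freq}]
Fix $x$ and let $E(r)=\int_{B_r(x)}|\nabla u|^2$. We use the target variations $(1+s\zeta)u$ and the domain variations $u\circ(\mathrm{id}+sZ)$, with $\zeta$ and $Z$ smooth and compactly supported. For almost every $r$ they give
\[
 E=\int_{\p B_r(x)}\langle u,\p_ru\rangle,\qquad
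 E'=\frac{n-2}rE+2\int_{\p B_r(x)}|\p_ru|^2 .
\]
The first identity implies $H'=(n-1)H/r+2E$, which is \eqref{eq:H} wherever $H>0$. On the same set,
\[
 N'=\frac{2r}{H^2}\Big(H\int_{\p B_r(x)}|\p_ru|^2-E^2\Big)\geq0
\]
by the Cauchy--Schwarz inequality. Equivalently, $\int_{\p B_r(x)}|r\p_ru|^2=H(\frac r2N'+N^2)$. Expanding the square gives \eqref{eq:pinch}.

If $H(r_0)>0$, then \eqref{eq:H} and monotonicity give
\[
 H(r)\geq(r/r_0)^{n-1+2N(r_0)}H(r_0)\qquad\text{for }r\leq r_0 .
\]
So a map equal to $o$ on a ball equals $o$ on every larger concentric ball in its domain, and hence everywhere. Since $H(r)=0$ forces $u=o$ on $B_r(x)$, we conclude that $H>0$. Finally, if $u(x)=o$, then $H(r)\leq Cr^{n+1}$ by the Lipschitz bound, so $N(r_0)\geq1$ for every $r_0$.
\end{proof}

\end{document}
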